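\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\Coker}{{\rm Coker}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Fil}{{\rm fil}}
\newcommand{\divf}{{\rm div}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\tor}{{\rm tor}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Injectivity of the reciprocity map for curves over henselian local fields}
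\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
The reciprocity map of a curve over a local field has a divisible kernel. We study
this kernel when $\F_q((t))$ is replaced by its subfield of algebraic Laurent series.
For every curve and every modulus, the kernel is then a $p$-primary torsion group.
It vanishes under a condition on the places of bad reduction, which holds for all
Mumford curves and all non-isotrivial elliptic curves. It does not vanish if the
Jacobian has positive $p$-rank and good reduction at every place.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
The reciprocity map of a local field is injective. For curves over local fields, the
theorems of Bloch \cite{Bloch}, Saito \cite{Saito} and Kato--Saito \cite{KS} give
less: the kernel is the maximal divisible subgroup of the class group.
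Hiranouchi \cite{Hiranouchi} and Krishna--Majumder \cite{KM} proved the same for
ramified coverings. These results are obtained with finite coefficients, so they do
not say whether the divisible subgroup is zero. See \cite{Luders} for a survey, and
\cite{GKR}, \cite{HS} for recent work on the torsion and divisible parts of related
groups.

One may hope that the kernel is caused by transcendental elements, and disappears over
a henselian field which is algebraic over a global field. The aim of this paper is to
examine this in positive characteristic. Away from $p$, the hope is always justified.
At $p$, the answer depends on the reduction of the curve at all places of the global
field, and not only at the given one.

\subsection{Main results}\label{sec:MR}
Let $k$ be the henselization of a global field of characteristic $p>0$ at a place
$v_0$, and let $\wh k$ be its completion. Let $X$ be a smooth, projective and
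geometrically connected curve over $k$, and $D\subset X$ an effective divisor.
We have the class group $C(X,D)$ and the reciprocity map
\[
\rho_{X|D}\colon C(X,D)\to C(X_{\wh k},D)\to\pi_1^{\ab}(X_{\wh k},D)
\]
(see \S~\ref{sec:Rec}). For $D=\emptyset$, this is the usual map
$SK_1(X)\to\pi_1^{\ab}(X)$. Let $C(X,D)_0$ be the kernel of the norm
$C(X,D)\to k^\times$, and put $V(X)=C(X,\emptyset)_0$.

\begin{thm}\label{thm:Main-1}
For all $X$ and $D$, the group $C(X,D)_0$ is torsion, and $\Ker(\rho_{X|D})$ is a
divisible $p$-primary torsion group.
\end{thm}

The curve $X$ is defined over a global field $K\subset k$, whose separable closure is
that of $k$. By a \emph{place}, we mean any place of this separable closure. Let $J$
be the Jacobian of $X$ and let $T=\varprojlim_m J[p^m](\ov k)$. This is a
$G_K$-module whose rank is the $p$-rank of $J$. Let
\[
T^{\deg}\subset T\otimes\Q_p
\]
be the subspace spanned by the vectors $t$ for which there is a place $w$ such that
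the inertia group of $w$ acts on $T$ through a finite quotient, and the orbit of $t$
under the decomposition group of $w$ is finite. It does not depend on $K$. Such
vectors come from the toric parts of degenerations of $J$. Our main result is the
following.

\begin{thm}\label{thm:Main-2}
Assume that $T^{\deg}=T\otimes\Q_p$. Then $\rho_{X|D}$ is injective for every $D$.
\end{thm}

Some hypothesis is necessary.

\begin{thm}\label{thm:Main-3}
Assume that $T\neq0$ and that $J$ has potentially good reduction at every place.
Then $\Ker(\rho_{X|D})\neq0$ for every $D$.
\end{thm}

\begin{cor}\label{cor:Main-4}
The map $\rho_{X|D}$ is injective for every $D$ in each of the following cases.
\begin{enumerate}
\item $J$ has $p$-rank zero.
\item $J$ has potentially purely toric reduction at some place. This includes all
Mumford curves over $k$.
\item $T\otimes\Q_p$ is an irreducible $G_K$-module, and at some place $J$ has bad
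semistable reduction with ordinary abelian part.
\end{enumerate}
If $J$ has $p$-rank one, then $\rho_{X|D}$ is injective if and only if $J$ fails to
have potentially good reduction at some place. In genus one, it is injective if and
only if $J$ is supersingular or $j(J)\notin\ov\F_p$.
\end{cor}

Under the hypothesis of Theorem~\ref{thm:Main-2}, the group $V(X)$ is finite, since its
image is finite by \cite{Saito} and \cite{Yoshida}. By \eqref{eqn:Suslin} below, the map
\[
{\rm dlog}\colon H^0(X,\sK_2)\otimes\Q_p/\Z_p\to
\varinjlim_m H^0(X,W_m\Omega^2_{X,\log})
\]
then has finite cokernel. This is an analogue in characteristic $p$ of the surjectivity
of the $p$-adic regulator, which Asakura \cite{Asakura} proved for certain Tate curves
over $p$-adic fields. There is also a consequence for the complete field.

\begin{cor}\label{cor:Main-5}
For every $X$ as above, the kernel of $SK_1(X_{\wh k})\to\pi_1^{\ab}(X_{\wh k})$ is
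uniquely divisible by every integer prime to $p$.
\end{cor}

These results have two limitations. If the $p$-rank is at least two,
Theorems~\ref{thm:Main-2} and~\ref{thm:Main-3} leave intermediate cases undecided.
We also prove nothing about the reciprocity map in mixed characteristic or in higher
dimension.

\subsection{Overview of proofs}\label{sec:Outline}
By \cite{KM} and an approximation argument, it is enough to show that $V(X)$ is torsion
and to decide which of its primary components have finite exponent.

The first step needs the fact that $H^1(Y,\sK_2)$ is torsion for a smooth projective
surface $Y$ over a finite field. This is a case of Parshin's conjecture, and the
function field analogue of a conjecture of Bloch \cite{Bloch}. The closest published
results that we know are those of Kahn \cite{Kahn} on varieties of abelian type and of
Kondo--Yasuda \cite{KY} on elliptic curves over function fields. Having no reference
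for the general case, we give a proof in \S~\ref{sec:Surf}. It is an averaging argument
in the spirit of Garland \cite{Garland}, and uses the codegree criterion for
quasi-random graphs \cite{CGW}. Relations coming from totally split hyperplane sections
also occur in Diem's index calculus \cite{Diem}. With Deligne's theory of weights,
this step settles the prime-to-$p$ part (\S~\ref{sec:Rec}).

The main difficulty is the $p$-part, where weights do not suffice, as
Theorem~\ref{thm:Main-3} shows. By duality, one has to make torsion classes capitulate
in extensions of $K$ in which $v_0$ splits. We do this in \S~\ref{sec:Iw}. Wild
ramification provides $\Z_p^r$-extensions with $r$ as large as we like. We choose one
for which the presentation matrix of the relevant Iwasawa module is generic to first
order. The degenerate places make this matrix drop rank only in codimension two, so the
module is torsion-free modulo local terms. The link between capitulation and the
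absence of divisorial torsion is familiar from Greenberg's generalized conjecture
(cf. \cite{LN}). The proofs are completed in \S~\ref{sec:p}.

\subsection{Notations}\label{sec:Notn}
For an abelian group $A$, we write $A[n]$, $A\{\ell\}$ and $A_\tor$ for its
$n$-torsion, $\ell$-primary torsion and torsion subgroups. For a place $v$ of a global
field $K$, the field $K_v$ is the henselization. The field $k$ is the union of the
global fields $K\subset k$ over which $X$ is defined and for which $k=K_{v_0}$. Only
such global subfields will be considered. Cohomology of $\sK_2$ is Zariski cohomology,
computed by the Gersten complex. All other cohomology is \'etale.

We put $\Z/n(2)=\mu_n^{\otimes2}$ if $p\nmid n$, and
$\Z/p^m(2)=W_m\Omega^2_{\log}[-2]$. For $W$ smooth over a field of characteristic $p$,
there are natural exact sequences
\begin{equation}\label{eqn:Suslin}
0\to H^0(W,\sK_2)/n\to H^2(W,\Z/n(2))\to H^1(W,\sK_2)[n]\to0,
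\end{equation}
compatible with change of $n$. For $p\nmid n$ this is due to Suslin \cite{Suslin}.
For $n=p^m$ it holds because $\sK_2$ has no $p$-torsion and
$\sK_2/p^m\cong W_m\Omega^2_{\log}$ (cf. \cite{GL}). If $Y$ is smooth and projective
over a finite field, then
\begin{equation}\label{eqn:CTSS}
H^i(Y,\Q_\ell/\Z_\ell(2))\ \text{ is finite for $i\le3$ and every prime $\ell$,}
\end{equation}
including $\ell=p$, by \cite[Thms.~2, 3]{CTSS}.

\section{$K$-cohomology of surfaces over finite fields}\label{sec:Surf}
The goal of this section is Corollary~\ref{cor:Fin}. Until \S~\ref{sec:Tors}, let $Y$
be a connected smooth projective surface over $\ov\F_p$, and let $\sO(1)$ be the fifth
power of a very ample line bundle. Every finite subscheme of length at most six imposes
independent conditions on $|\sO(1)|$. Let $d=\dim|\sO(1)|$ and let $e$ be the
self-intersection number of $\sO(1)$. We fix a model over a finite field and let $\F_q$
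run through its extensions.

\subsection{Totally split hyperplane sections}
Let $\sH$ be the set of smooth members of $|\sO(1)|$ defined over $\F_q$. We say that
$H\in\sH$ \emph{splits} a curve $C$ if it meets $C$ transversally and only in
$\F_q$-rational points.

\begin{lem}\label{lem:Count}
Let $(C_\alpha)$ be at most two distinct smooth, geometrically irreducible curves on
$Y$ defined over $\F_q$. Let $P\subset Y(\F_q)$ have $m\le2$ elements. Put
$e_\alpha=\deg C_\alpha$ and $m_\alpha=|P\cap C_\alpha|$. The number of $H\in\sH$ which
contain $P$ and split every $C_\alpha$ is
\[
\Big(\prod_\alpha\frac1{(e_\alpha-m_\alpha)!}+O(q^{-1/2})\Big)q^{d-m}.
\]
The implied constant depends only on $Y$, $\sO(1)$ and the $e_\alpha$.
\end{lem}
\begin{proof}
Let $\Pi$ be the linear system of members through $P$. It has dimension $d-m$. A count
of dimensions shows that the smooth members transversal to every $C_\alpha$ form a dense
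open subset $\Pi^o$. The points of $(H\cap C_\alpha)\setminus P$ form an \'etale cover
$I_\alpha\to\Pi^o$ of degree $e_\alpha-m_\alpha$. We claim that the geometric monodromy
group of these covers is the product of the symmetric groups.

The variety of triples $(H,y,y')$ with $y\ne y'$ in $(H\cap C_\alpha)\setminus P$ is
open in a projective bundle over an open subset of $C_\alpha\times C_\alpha$. Hence the
monodromy is doubly transitive on $I_\alpha$. Now fix $y\in C_\alpha$ outside $P$ and
outside the other curve. By the independence of conditions, a general $H_*\in\Pi$
tangent to $C_\alpha$ at $y$ has contact of order exactly two there, and is transversal
to the curves elsewhere. The incidence variety
$\{(y',H)\in(C_\alpha\setminus P)\times\Pi\mid y'\in H\}$ is smooth. Over the strict
henselization of $\Pi$ at $H_*$, the covers therefore split into sections and one normal
connected piece of degree two. This gives a transposition of $I_\alpha$ which acts
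trivially on the other cover, and the claim follows.

So the variety of $H\in\Pi^o$ with orderings of the fibers of all $I_\alpha$ is
geometrically irreducible. It is defined by a bounded number of equations and
inequations of bounded degree. The Lang--Weil estimate \cite{LW} gives the result.
\end{proof}

\subsection{Two averaging lemmas}
\begin{lem}\label{lem:Avg-1}
Let $\phi(H,x)\in\R$ be given for all smooth $H\in|\sO(1)|$ and all closed points
$x\in H$. Assume that
\begin{equation}\label{eqn:Rel}
\sum_{y\in H\cap H'}\phi(H,y)=\sum_{y\in H\cap H'}\phi(H',y)
\end{equation}
whenever $H$ and $H'$ are transversal. Then $\phi(H,x)$ depends only on $x$.
\end{lem}
\begin{proof}
It suffices to treat the pairs $(H,x)$ defined over $\F_q$, for all large $q$. Let
$\sH_P$ be the set of $H\in\sH$ containing $P$. After subtracting a function of $x$, we
may assume that $\phi_x=\phi(-,x)$ has sum zero on $\sH_x$ for each $x\in Y(\F_q)$. We
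must show that $\Phi=\sum_{(H,x)}\phi(H,x)^2$ is zero.

For $|P|=m\in\{1,2\}$, let $A_P$ be the adjacency matrix of the symmetric relation
`$H$ splits $H'$' on $\sH_P$. Let $c_m=1/(e-m)!$, and let $B_P$ be obtained by
subtracting $c_m$ from every entry of $A_P$. By Lemma~\ref{lem:Count}, applied to zero,
one and two curves, the off-diagonal entries of $B_P^2$ are $O(q^{d-m-1/2})$. Its
diagonal entries are $O(q^{d-m})$. Hence the operator norm of $B_P$ satisfies
\begin{equation}\label{eqn:Gap}
\|B_P\|=O(q^{d-m-1/4}).
\end{equation}

Multiply \eqref{eqn:Rel} by $\phi(H,x)$, and sum over all $H,H'\in\sH$ which split each
other and all $x\in H\cap H'$. Separating $y=x$ from $y\neq x$, we get
$T_1+T_3=T_2+T_4$, where
\[
T_1=\sum\phi(H,x)^2,\qquad T_2=\sum\phi(H,x)\phi(H',x),
\]
\[
T_3=\sum_{y\ne x}\phi(H,x)\phi(H,y),\qquad T_4=\sum_{y\neq x}\phi(H,x)\phi(H',y).
\]
By Lemma~\ref{lem:Count}, $T_1=(c_1+O(q^{-1/2}))q^{d-1}\Phi$. The same lemma and the
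bound $|H(\F_q)|=O(q)$ give
\[
T_3=c_2q^{d-2}\sum_H\Big(\sum_x\phi(H,x)\Big)^2+O(q^{d-3/2})\Phi .
\]
The first term on the right is non-negative. By \eqref{eqn:Gap} and our normalization,
$T_2=O(q^{d-5/4})\Phi$.

For $x\ne y$, let $s(x,y)$ be the sum of $\phi_x$ over $\sH_{\{x,y\}}$. We have
$\sum_{x\ne y}\|\phi_x|_{\sH_{\{x,y\}}}\|^2=O(q)\Phi$. So \eqref{eqn:Gap} with $m=2$
gives
\[
(e-1)T_2=\sum_{x\ne y}\langle\phi_x,A_{\{x,y\}}\phi_x\rangle
=c_2\sum_{x\neq y}s(x,y)^2+O(q^{d-5/4})\Phi,
\]
\[
T_4=\sum_{x\ne y}\langle\phi_x,A_{\{x,y\}}\phi_y\rangle
=c_2\sum_{x\neq y}s(x,y)s(y,x)+O(q^{d-5/4})\Phi .
\]
The first line shows that $\sum s(x,y)^2=O(q^{d-5/4})\Phi$. The second then shows that
$T_4=O(q^{d-5/4})\Phi$. We conclude that $q^{d-1}\Phi\le O(q^{d-5/4})\Phi$, with a
constant independent of $\phi$. Hence $\Phi=0$ for large $q$.
\end{proof}

\begin{lem}\label{lem:Avg-2}
Let $C_1\ne C_2$ be smooth irreducible curves on $Y$, and put
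$C_\alpha^o=C_\alpha\setminus(C_1\cap C_2)$. Let $a$ be a real function on the closed
points of $C_1^o\cup C_2^o$. Assume that $\sum_{x\in H}a(x)$ takes the same value for all
smooth $H\in|\sO(1)|$ which are transversal to both curves and avoid $C_1\cap C_2$. Then
$a$ is constant on each $C_\alpha^o$.
\end{lem}
\begin{proof}
Restrict $a$ to the $\F_q$-points, for $q$ large. After subtracting a constant on each
curve, we may assume that it has sum zero on each $C^o_\alpha(\F_q)$. Let $\sH'$ be the
set of $H\in\sH$ which split both curves and avoid $C_1\cap C_2$. The last condition
changes the counts of Lemma~\ref{lem:Count}, for $P\subset C_1^o\cup C_2^o$, only by
$O(q^{d-m-1})$. Put $\sigma(H)=\sum_{x\in H}a(x)$. Since the main terms of the counts
depend only on the $m_\alpha$, we get for some constant $c>0$
\[
\sum_{\sH'}\sigma(H)^2\ge\big(cq^{d-1}-O(q^{d-3/2})\big)\|a\|^2,\qquad
\sum_{\sH'}\sigma(H)=O(q^{d-1})\|a\|.
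\]
As $\sigma$ is constant, the first sum equals
$|\sH'|^{-1}(\sum\sigma(H))^2=O(q^{d-2})\|a\|^2$. Hence $a=0$.
\end{proof}

\begin{prop}\label{prop:Tors}
The group $H^1(Y,\sK_2)$ is torsion.
\end{prop}
\begin{proof}
A class is represented by $\xi=\sum(C_i,u_i)$ with $\sum\divf(u_i)=0$. Choose a sequence
of point blow-ups $Y'\to Y$ making all $C_i$ smooth. On $Y'$, the cycle
$\sum\divf(u_i)$ has degree zero on each fiber. The exceptional fibers are trees of
projective lines. So $\xi$ is the push-forward of a cocycle on $Y'$ whose components are
smooth. We may therefore assume that the $C_i$ are smooth.

It suffices to show that $\phi(\xi)=0$ for every homomorphism
$\phi=(\phi_C)\colon\bigoplus_C\ov\F_p(C)^\times\to\R$ which kills the tame symbols.
Since $\ov\F_p^\times$ is torsion, for each smooth $C$ we can choose numbers $\phi(C,x)$
with $\phi_C(u)=\sum_x{\rm ord}_x(u)\phi(C,x)$. For distinct smooth
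$H,H'\in|\sO(1)|$, put
\[
\omega(H,H')=\sum_x(H\cdot H')_x\big(\phi(H,x)-\phi(H',x)\big).
\]
Let $h_i$ be an equation of $H_i$. The tame symbol of $\{h_1/h_0,h_2/h_0\}$ gives
\[
\omega(H_0,H_1)+\omega(H_1,H_2)+\omega(H_2,H_0)=0.
\]
Hence $\omega(H,H')=b(H)-b(H')$ for some function $b$. Replacing $\phi(H,x)$ by
$\phi(H,x)-b(H)/e$ does not change $\phi_H$, and makes $\omega=0$. By
Lemma~\ref{lem:Avg-1}, $\phi(H,x)=\alpha(x)$ for some function $\alpha$. We replace
$\phi$ by $\phi-\alpha\circ\divf$, which does not change $\phi(\xi)$. Now $\phi_H=0$ for
all smooth $H\in|\sO(1)|$.

Let $(C,u)$ be a term of $\xi$. For $m\gg0$, there is a smooth irreducible curve
$C'\ne C$ avoiding $\divf(u)$ with $C+C'-mH_0=\divf(f)$ for some $f$. The tame symbol of
$\{f,h_2/h_1\}$ gives $\phi_C(h_2/h_1)+\phi_{C'}(h_2/h_1)=0$. By Lemma~\ref{lem:Avg-2},
$\phi(C,-)$ is constant on $C\setminus C'$. Hence $\phi_C(u)=0$.
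\end{proof}

\subsection{Consequences}\label{sec:Tors}
\begin{cor}\label{cor:Fin}
\begin{enumerate}
\item If $W$ is open in a smooth projective surface $Y$ over a finite field, then
$H^1(W,\sK_2)\{\ell\}$ is finite for every prime $\ell$.
\item For $X/k$ as in \S~\ref{sec:MR}, the group $V(X)$ is torsion.
\end{enumerate}
\end{cor}
\begin{proof}
By Proposition~\ref{prop:Tors} and a norm argument, $H^1(Y,\sK_2)$ is torsion. Its
primary components are finite by \eqref{eqn:Suslin} and \eqref{eqn:CTSS}. The last term
of the exact sequence
\[
H^1(Y,\sK_2)\to H^1(W,\sK_2)\to\CH_0(Y\setminus W)
\]
is finitely generated. This proves (1).

An element of $V(X)$ comes from $z\in V(X_K)$ for a global field $K\subset k$. Let $Y$
be a regular projective model of $X_K$ over the complete curve of $K$. The boundary of
$z$ in $\CH_0(Y_v)$ has degree zero for every fiber $Y_v$, and is zero for almost all
$v$. The degree zero part of $\CH_0(Y_v)$ is finite. So a multiple of $z$ comes from
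$H^1(Y,\sK_2)$, which proves (2).
\end{proof}

\section{Capitulation in wildly ramified towers}\label{sec:Iw}
In this section, $K$ is a global field of characteristic $p$, and $U$ is a non-empty
affine open subset of its complete curve, with complement $Z$. The main result is
Proposition~\ref{prop:Cap}.

\subsection{Cohomology with compact support}
Let $N$ be a finite locally constant $p$-primary sheaf on $U$. Then $H^2(U,N)=0$, and
there is an exact sequence (cf. \cite[II.2.3]{Milne})
\begin{equation}\label{eqn:Comp}
\cdots\to H^i(U,N)\to\bigoplus_{v\in Z}H^i(K_v,N)\xrightarrow{(\partial_v)}
H^{i+1}_c(U,N)\to H^{i+1}(U,N)\to\cdots.
\end{equation}
Let $\ov U=U\otimes_{\F_p}\ov\F_p$. The group $H^i_c(\ov U,N)$ is finite, and it is zero
for $i\ne1$ because a curve over $\ov\F_p$ has $p$-cohomological dimension at most one.
So $H^1_c(\ov U,-)$ is exact. The groups $H^1_c(U,N)$ and $H^2_c(U,N)$ are the kernel
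and cokernel of $\varphi-1$ on $H^1_c(\ov U,N)$, where $\varphi$ is the Frobenius.

If $N$ is a sheaf of free modules over a finite local ring $R$, exactness shows that
$H^1_c(\ov U,N)$ is free over $R$ and commutes with change of $R$. We extend all this to
complete Noetherian local coefficient rings by taking inverse limits.

We have $H^1(K_v,\F_p)=K_v/\{a^p-a\}$, which is a quotient of $K_v$ by an open subgroup.
Strong approximation therefore shows that, for every $w\in Z$,
\begin{equation}\label{eqn:SA}
H^1(U,\F_p)\to\bigoplus_{v\in Z\setminus\{w\}}H^1(K_v,\F_p)\ \text{ is surjective.}
\end{equation}
By \eqref{eqn:Comp}, each $\partial_w\colon H^1(K_w,\F_p)\to H^2_c(U,\F_p)$ is then
surjective.

\subsection{The statement}
Let $L$ be a lisse sheaf of free $\Z_p$-modules of rank $\gamma\ge1$ on $U$ such that
$\ov L=L/p$ is constant. For a place $v$, put
\[
A_v=H^1(K_v,L)_\tor,\qquad \ov A_v=A_v/p\subset H^1(K_v,\F_p)\otimes\ov L.
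\]
The group $A_v$ is finite, being the quotient of $H^0(K_v,L\otimes\Q_p/\Z_p)$ by its
divisible part. The cohomology sequence of $0\to L\to L\to\ov L\to0$ gives
\begin{equation}\label{eqn:Dim}
\dim\ov A_v=\gamma-\rk\,H^0(K_v,L).
\end{equation}

\begin{prop}\label{prop:Cap}
Let $v_0\in S\subset Z$, and let $t_1,\dots,t_\gamma$ be a basis of $\Hom(\ov L,\F_p)$.
Assume that
\begin{enumerate}
\item for each $v\in S\setminus\{v_0\}$, there is a line $E_v\subset H^1(K_v,\F_p)$ with
$\ov A_v\subset E_v\otimes\ov L$;
\item for each $i$, at least $\gamma^2+\gamma$ places $v\in S\setminus\{v_0\}$ satisfy
$\ov A_v\subset E_v\otimes\Ker(t_i)$.
\end{enumerate}
Then there is an \'etale map $U'\to U$ from a non-empty connected affine curve, in whose
function field all places of $S$ split completely, such that the trace maps
$H^2_c(U',L)_\tor$ into $\sum_{v\in S}\partial_v(A_v)$.
\end{prop}

The proof takes up the rest of this section. We are free to shrink $U$.

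\subsection{Choice of the tower}
Choose a finite-dimensional $E_{v_0}\subset H^1(K_{v_0},\F_p)$ with
$\ov A_{v_0}\subset E_{v_0}\otimes\ov L$. Put $\Sigma=Z\setminus S$. We may assume that
$|\Sigma|\ge2$.

Only finitely many classes in $H^1(U,\F_p)$ restrict into $E_v$ for all $v\in S$ and to
zero for all $v\in\Sigma$. For each such class that is non-zero, we remove from $U$ a
point at which it is non-zero. Such a point exists by Chebotarev's theorem. A class on
the smaller curve which is zero at the removed points extends over them. So we may now
assume that the only such class is zero.

Fix $w\in\Sigma$, let $a=|\Sigma|-1$, and put
\[
\fX=H^1_c(U,\F_p)\Big/\sum_{v\in S}\partial_v H^0(K_v,\F_p),\qquad \fY=H^2_c(U,\F_p).
\]
By \eqref{eqn:Comp}, our assumption has the following consequences. We have
$H^1_c(U,\F_p)=\F_p^Z/\F_p$. The elements $\partial_v(1)$, for
$v\in\Sigma\setminus\{w\}$, form a basis of $\fX$. The space $\fY$ has the same dimension
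as $H^1_c(U,\F_p)$, namely $a+|S|$. Finally, $\bigoplus_{v\in S}E_v$ injects into $\fY$.
We put
\[
\sA=\bigoplus_{v\in S}\ov A_v\subset\fY\otimes\ov L.
\]

A class $\delta\in H^1(U,\F_p)$ defines an extension of $\F_p$ by $\F_p$, and hence a
connecting map $H^1_c(U,\F_p)\to\fY$. Up to a fixed sign, this map sends $\partial_v(1)$
to $\partial_v(\delta|_{K_v})$. If $\delta$ is zero at the places of $S$, we thus obtain
a map $\mu_\delta\colon\fX\to\fY$.

\begin{lem}\label{lem:Tower}
There is a quotient $\Gamma\cong\Z_p^r$ of $\pi_1(U)$, trivial on the decomposition
groups at $S$, such that $\delta\mapsto\mu_\delta$ is an isomorphism
$\Hom(\Gamma,\F_p)\xrightarrow{\cong}\Hom(\fX,\fY)$.
\end{lem}
\begin{proof}
By \eqref{eqn:SA}, we can prescribe $\delta$ at all places of $Z\setminus\{w\}$, and
each $\partial_v$ is surjective onto $\fY$. So there are classes
$\delta_1,\dots,\delta_r$, zero at $S$, for which the $\mu_{\delta_j}$ form a basis of
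$\Hom(\fX,\fY)$.

A class in $H^1(U,\Z/p^m)$ which is zero at $S$ lifts to $H^1(U,\Z/p^{m+1})$, because
$H^2(U,\F_p)=0$. By \eqref{eqn:SA}, we can correct the lift so that it is zero at $S$.
Thus each $\delta_j$ lifts to a character $\pi_1(U)\to\Z_p$ which is zero at $S$. These
characters are independent modulo $p$, so they define the required quotient.
\end{proof}

\subsection{The degeneracy locus}
\begin{lem}\label{lem:Codim}
Extend scalars to $\ov\F_p$. The set of $\mu\in\Hom(\fX,\fY)$ for which
\[
\mu\otimes1\colon\fX\otimes\ov L\to(\fY\otimes\ov L)/\sA
\]
is not injective has codimension at least two.
\end{lem}
\begin{proof}
The non-injective $\mu$ form a set of codimension $|S|+1\ge2$. If $\mu$ is injective,
the displayed map has a kernel exactly when $\mu(\fX)\otimes\ov L$ contains a non-zero
$\xi\in\sA$.

Suppose that $\xi$ has tensor rank $\rho\geq 1$. Let $\fY_\xi\subset\fY$ and
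$L_\xi\subset\ov L$ be the $\rho$-dimensional subspaces with
$\xi\in\fY_\xi\otimes L_\xi$. For fixed $\xi$, the condition
$\fY_\xi\subset\mu(\fX)$ on an injective $\mu$ either cannot hold or has codimension
$\rho|S|$.

We now count the $\xi$ of rank $\rho$. The subspace $L_\xi$ depends on at most
$\gamma^2$ parameters. Since the $E_v$ are independent in $\fY$, we have
\[
\sA\cap(\fY\otimes L_\xi)=\bigoplus_{v\in S}\ov A_v\cap(E_v\otimes L_\xi).
\]
The summand at $v_0$ has dimension at most $\gamma$, and the others have dimension at
most $\rho$. Some $t_i$ is non-zero on $L_\xi$. So at least $\gamma^2+\gamma$ of the
other summands have dimension at most $\rho-1$. Up to scalars, the $\xi$ of rank $\rho$
therefore form a set of dimension at most
\[
\gamma^2+\gamma+\rho(|S|-1)-(\gamma^2+\gamma)-1\le\rho|S|-2.
\]
This proves the lemma.
\end{proof}

\subsection{The Iwasawa module}
Let $\Lambda=\Z_p[[\Gamma]]$ and $\Omega=\Lambda/p$, and let $\fm$ be the maximal ideal
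of $\Omega$. The group $\pi_1(U)$ acts on $\Lambda$ through $\Gamma$. Put
$M=H^2_c(U,L\otimes\Lambda)$. This is a finitely generated $\Lambda$-module. For
$v\in S$, the inclusion $L\to L\otimes\Lambda$ is $G_{K_v}$-equivariant, so that
$\partial_v$ maps $A_v$ to $M$. Let
\[
M'=M\Big/\sum_{v\in S}\Lambda\,\partial_v(A_v),\qquad
h=\sum_{v\in S}\rk\,H^0(K_v,L).
\]

\begin{lem}\label{lem:TF-1}
The $\Omega$-module $M'/p$ is torsion-free of rank $h$.
\end{lem}
\begin{proof}
Let $P=H^1_c(\ov U,\Omega)$. The $\partial_v$, for $v\in S$, give a map
$\Omega^S\to\Ker(\varphi-1)\subset P$. It is injective modulo $\fm$, hence split
injective. Modulo $\fm$, the map $\varphi-1\colon P/\Omega^S\to P$ has kernel $\fX$ and
cokernel $\fY$. After splitting off an isomorphism, we get a presentation
\[
\fX\otimes\Omega\xrightarrow{\mu}\fY\otimes\Omega\to H^2_c(U,\Omega)\to0
\]
whose entries lie in $\fm$. The tangent space of $\Omega$ is $\Hom(\Gamma,\F_p)$. Base
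change along the map $\Omega\to\F_p[\epsilon]$ given by a tangent vector $\delta$ shows
that the derivative of $\mu$ in the direction $\delta$ is, up to sign, the connecting
map $\mu_\delta$.

As $\ov L$ is constant, $M/p=H^2_c(U,\Omega)\otimes\ov L$. The extra relations defining
$M'/p$ lift to a map $\sA\otimes\Omega\to\fY\otimes\ov L\otimes\Omega$. Modulo $\fm$,
this is the inclusion of $\sA$, so its cokernel $Q$ is free. Thus $M'/p$ is the cokernel
of a map $\nu\colon\fX\otimes\ov L\otimes\Omega\to Q$ with entries in $\fm$. By
Lemma~\ref{lem:Tower}, the linear part of $\nu$ is the universal map of
Lemma~\ref{lem:Codim}.

Let $I$ be the ideal of minors of $\nu$ of size $a\gamma$. Its initial ideal contains
the corresponding minors of the linear part. So $I$ has height at least two, by
Lemma~\ref{lem:Codim}. It follows that $\nu$ is injective, and that its cokernel is
free at all primes of height at most one. A module of projective dimension at most one
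over a regular ring has no associated prime of larger height. Hence $M'/p$ is
torsion-free. Its rank is $\gamma|S|-\dim\sA$, which equals $h$ by \eqref{eqn:Dim}.
\end{proof}

\begin{lem}\label{lem:TF-2}
The $\Lambda$-module $M'$ is torsion-free.
\end{lem}
\begin{proof}
Since $\Sigma\ne\emptyset$, the sequence \eqref{eqn:Comp} embeds
$\bigoplus_{v\in S}H^0(K_v,L)\otimes\Lambda$ into $H^1_c(U,L\otimes\Lambda)$. The kernel
and cokernel of $\varphi-1$ have the same rank. Hence $\rk\,M'=\rk\,M\ge h$.

Let $\tau$ be the torsion submodule of $M'$, and let $M''=M'/\tau$. The sequence
\[
0\to\tau/p\to M'/p\to M''/p\to0
\]
is exact. Localizing at the prime $(p)$, we see that $M''/p$ has $\Omega$-rank
$\rk\,M'\ge h$. By Lemma~\ref{lem:TF-1}, $\tau/p$ is then torsion-free of rank zero. So
$\tau=0$, by Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Cap}]
Let $U_n\to U$ be the covering with group $\Gamma/p^n$, and put $M_n=H^2_c(U_n,L)$. By
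Shapiro's lemma and the right exactness of $H^2_c$, we have
$M_n=M\otimes_\Lambda\Z_p[\Gamma/p^n]$. The transition maps are the traces, and
$M=\varprojlim M_n$.

Let $x\in\varprojlim(M_n)_\tor\subset M$. Every $\Lambda$-linear map $M\to\Lambda$ kills
$x$, because the rings $\Z_p[\Gamma/p^n]$ have no $\Z_p$-torsion. By
Lemma~\ref{lem:TF-2}, $M'$ embeds in a free module, so $x$ is zero in $M'$. The image of
$x$ in $M_0$ therefore lies in $\sum_{v\in S}\partial_v(A_v)$. The groups $(M_n)_\tor$
are finite. So for large $n$, the image of $(M_n)_\tor$ in $M_0$ equals the image of the
inverse limit. We take $U'=U_n$.
\end{proof}

\section{Reciprocity map for curves}\label{sec:Rec}
We return to the setting of \S~\ref{sec:MR}. In this section we prove
Theorem~\ref{thm:Main-1} and Corollary~\ref{cor:Main-5}.

\subsection{The class group}
Write $D=\sum n_x[x]$ and $F=k(X)$. Let $\Fil^n_xK_2(F)$ be the subgroup generated by
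the symbols $\{f,g\}$ with $f\in1+\fm_x^n$ and $g\in F^\times$. Let
$\Fil_DK_2(F)=\bigcap_{x\in D}\Fil^{n_x}_xK_2(F)$. We set
\[
C(X,D)=\Coker\Big(\Fil_DK_2(F)\xrightarrow{\partial}\bigoplus_{x\notin D}k(x)^\times\Big),
\]
where $\partial$ is the tame symbol. Thus $C(X,\emptyset)=SK_1(X)=H^1(X,\sK_2)$.

Over $\wh k$, this is the class group of \cite{Hiranouchi} and \cite{KM}
(see \cite[Lem.~5.2]{KM}). We use the following facts about it. The reciprocity map of
$(X_{\wh k},D)$ is compatible with that of $\wh k$ via the norm. Its kernel is divisible,
and the image of $C(X_{\wh k},D)_0$ has finite exponent
\cite[Thm.~1.1, Lem.~8.8]{KM}.

\begin{lem}\label{lem:Approx}
The map $C(X,D)/n\to C(X_{\wh k},D)/n$ is injective for every $n\ge1$.
\end{lem}
\begin{proof}
Let $z\in\bigoplus_{x\notin D}k(x)^\times$, and suppose that $z=ny+\partial\beta$ over
$\wh k$, with $\beta\in\Fil_DK_2(\wh k(X))$. We write $\beta$ as a sum of symbols. For
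each $x\in D$, we also write it as a sum of generators of $\Fil_x^{n_x}$. These
expressions agree because of finitely many multiplicative and Steinberg relations among
finitely many functions.

All these data descend to a finitely generated $k$-algebra $R\subset\wh k$. After
enlarging $R$, the closed points involved extend to pairwise disjoint Cartier divisors
$Z_j\subset X_R$ which are finite and flat over $R$. We may also assume that the divisors
of the functions are sums of the $Z_j$, that the coefficients of the cycles are units on
the $Z_j$, and that all identities and congruences hold over $R$.

By Greenberg's approximation theorem \cite{Greenberg}, $R$ has a $k$-point. Specialize
there, sending $(Z_j,u)$ to $\sum_x(x,u(x)^{e_x})$, where $\sum e_x[x]$ is the fiber of
$Z_j$. The explicit formula for the tame symbol shows that specialization commutes with
$\partial$. We obtain a relation $z=ny'+\partial\beta'$ over $k$ with
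$\beta'\in\Fil_DK_2(F)$.
\end{proof}

\begin{lem}\label{lem:Ker}
The group $\Ker(\rho_{X|D})$ is divisible. It equals $m\,C(X,D)_0$ for some $m\ge1$.
\end{lem}
\begin{proof}
The kernel lies in $C(X,D)_0$ because the reciprocity map of $\wh k$ is injective.
Choose $m\geq 1$ which kills $\rho_{X|D}(C(X,D)_0)$, and let $m'$ be the number of roots
of unity in $k$. Let $z$ be in the kernel and let $n\ge1$. By Lemma~\ref{lem:Approx},
$z=nmm'y$ for some $y\in C(X,D)$. The norm of $y$ is a root of unity, so
$m'y\in C(X,D)_0$. Hence $z\in nm\,C(X,D)_0\subset n\,\Ker(\rho_{X|D})$.
\end{proof}

\begin{lem}\label{lem:Mod}
The map $C(X,D)_0\to V(X)$ is surjective. Its kernel is a torsion group whose primary
components have finite exponent.
\end{lem}
\begin{proof}
Surjectivity follows from weak approximation at the points of $D$. The kernel is a
subquotient of $\bigoplus_{x\in D}\Ker(\partial_x)/\Fil^{n_x}_xK_2(F)$. The group
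$\Fil^1_x/\Fil_x^{n_x}$ is killed by any power of $p$ exceeding $n_x$, and
$\Ker(\partial_x)/\Fil^1_x\cong K_2(k(x))$.

The field $k(x)$ is a union of global fields of characteristic $p$. So $K_2(k(x))$ is
torsion and has no $p$-torsion \cite{BT}. For $\ell\ne p$, its $\ell$-primary component
is a quotient of the finite group $H^1(k(x),\Q_\ell/\Z_\ell(2))$ \cite{Suslin}.
\end{proof}

\subsection{The prime-to-$p$ part}
\begin{prop}\label{prop:ell}
For every prime $\ell\neq p$, the groups $SK_1(X)\{\ell\}$ and
$SK_1(X_{\wh k})\{\ell\}$ are finite.
\end{prop}
\begin{proof}
All \'etale cohomology groups in this proof have coefficients $\Q_\ell/\Z_\ell(2)$.
Choose a global field $K\subset k$ and a regular projective model $Y$ of $X_K$. Let
$Y_0$ be its fiber at $v_0$ and put $W=Y\setminus Y_0$. By excision and proper base
change, we have exact sequences
\[
H^2(W)\to H^3_{Y_0}(Y)\to H^3(Y),\qquad H^2(Y_0)\to H^2(X)\to H^3_{Y_0}(Y).
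\]
The group $H^3(Y)$ is finite by \eqref{eqn:CTSS}. The group $H^2(Y_0)$ is finite, because
the geometric cohomology of a proper curve has weights at most two. So $H^2(W)\to H^2(X)$
has finite cokernel. Moreover, $H^2(X)=H^2(X_{\wh k})$.

By \eqref{eqn:Suslin}, the image of $H^1(W,\sK_2)\{\ell\}$ therefore has finite index in
both groups of the statement. We conclude by Corollary~\ref{cor:Fin}(1).
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:Main-1} and Corollary~\ref{cor:Main-5}]
By Corollary~\ref{cor:Fin}(2) and Lemma~\ref{lem:Mod}, the group $C(X,D)_0$ is torsion.
By Proposition~\ref{prop:ell}, its $\ell$-primary components have finite exponent for
$\ell\ne p$. The theorem now follows from Lemma~\ref{lem:Ker}.

The kernel in the corollary is divisible. Its $\ell$-primary torsion is therefore both
divisible and finite, hence zero.
\end{proof}

\section{The $p$-primary part of the kernel}\label{sec:p}
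In view of Lemmas~\ref{lem:Ker} and~\ref{lem:Mod} and Theorem~\ref{thm:Main-1}, the map
$\rho_{X|D}$ is injective if and only if $V(X)\{p\}=SK_1(X)\{p\}$ has finite exponent. We
now prove or disprove this under the hypotheses of \S~\ref{sec:MR}.

\subsection{Duality}
Let $K\subset k$ be a global field. Let $f\colon W\to U$ be a smooth projective model of
$X_K$ over an affine open subset of the curve of $K$, with fibers of constant $p$-rank.
Then $L_0=R^1f_*\Z_p$ is lisse with generic stalk $\Hom(T,\Z_p)$, and
$R^1f_*\Z/p^m=L_0/p^m$. The group $SK_1(X)$ is the direct limit of the groups
$H^1(W,\sK_2)$.

The duality theorem of \cite{Moser} and \cite{JSS} gives a perfect pairing of finite
groups
\[
H^0(W,W_m\Omega^2_{W,\log})\times H^3_c(W,\Z/p^m)\to\Z/p^m .
\]
Under this pairing, \'etale pull-back is dual to the trace. Since $R^2f_*\Z/p^m=0$, the
Leray spectral sequence gives $H^3_c(W,\Z/p^m)=H^2_c(U,L_0/p^m)$. So \eqref{eqn:Suslin}
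yields an exact sequence
\begin{equation}\label{eqn:Dual}
0\to H^0(W,\sK_2)\otimes\Q_p/\Z_p\to H^2_c(U,L_0)^\vee\to H^1(W,\sK_2)\{p\}\to0,
\end{equation}
where $\vee$ denotes the Pontryagin dual. The left term is divisible, and the right term
is finite by Corollary~\ref{cor:Fin}(1). Hence
\begin{equation}\label{eqn:Dual-1}
H^1(W,\sK_2)\{p\}\cong\big(H^2_c(U,L_0)_\tor\big)^\vee .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:Main-2}}
If $T=0$, then $SK_1(X)\{p\}=0$ by \eqref{eqn:Dual-1}. Assume that $T$ has rank
$\gamma\ge1$. By a norm argument, we may replace $k$ by a finite separable extension.

Choose a basis $t_1,\dots,t_\gamma$ of $T\otimes\Q_p$ and places $w_1,\dots,w_\gamma$ as
in the definition of $T^{\deg}$. Put $T'=\bigoplus\Z_pt_i$. After enlarging $k$, there is
a global field $K_0\subset k$ with the following properties.
\begin{itemize}
\item $G_{K_0}$ preserves $T'$ and acts trivially on $T'/p$.
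\item The decomposition group of $w_i$ in $G_{K_0}$ fixes $t_i$, and its inertia
subgroup acts trivially on $T'$.
\end{itemize}
Put $L=\Hom(T',\Z_p)$. There are equivariant maps $L_0\to L\to L_0$ whose composite is
$p^b$ for some $b$. Let $p^N$ kill the finite group $A_{v_0}=H^1(k,L)_\tor$. We shall
show that $p^{N+b}$ kills $SK_1(X)\{p\}$.

Let $z\in H^1(W,\sK_2)\{p\}$, for a model $W\to U$ over a global field $K$ with
$K_0\subset K\subset k$. Let $c_i$ be the place of $K$ below $w_i$. We may assume that
$v_0$ and the $c_i$ lie outside $U$. Choose $m\ge1$ such that $p^m$ kills all the groups
$A_{c_i}$.

By weak approximation and Krasner's lemma, there is a finite separable extension $K'/K$
with the following two properties. It has a place of local degree one above $v_0$. It
has at least $\gamma^2+\gamma$ totally ramified places of local degree $p^m$ above each
$c_i$. We use the first place to embed $K'$ in $k$, and denote it again by $v_0$. Let $S$
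consist of $v_0$ and the chosen ramified places.

Let $c\in S$ be one of the ramified places above $c_i$. As $L$ is unramified at $c$, the
group $A_c$ is the torsion subgroup of the group of unramified classes
$L/({\rm Frob}_c-1)L$. This has two consequences.

First, $A_c$ is the restriction of $A_{c_i}$, since the residue fields agree. Its
corestriction to $K_{c_i}$ is therefore $p^mA_{c_i}=0$.

Second, ${\rm Frob}_c$ fixes a $G_K$-conjugate of $t_i$. This conjugate is congruent to
$t_i$ modulo $p$, and it kills the torsion of $L/({\rm Frob}_c-1)L$. Hence
$\ov A_c\subset E_c\otimes\Ker(t_i\bmod p)$, where $E_c$ is the line of unramified
characters.

So Proposition~\ref{prop:Cap} applies over $K'$. It gives an \'etale map $U'\to U$ whose
function field lies in $k$, because $v_0$ splits completely in it over $K'$. The trace is
compatible with the local corestrictions. By the first consequence above, it maps
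$H^2_c(U',L)_\tor$ into $\partial_{v_0}(A_{v_0})\subset H^2_c(U,L)$. The trace
\[
H^2_c(U',L_0)_\tor\to H^2_c(U,L_0)_\tor
\]
is thus killed by $p^{N+b}$. By \eqref{eqn:Dual-1}, $p^{N+b}z$ vanishes on
$W\times_UU'$, and hence on $X$. \qed

\subsection{Proof of Theorem~\ref{thm:Main-3}}
We first show that $H^0(X_K,\sK_2)\otimes\Q_p/\Z_p=0$ for every global field
$K\subset k$. This group is divisible, so by a norm argument we may replace $K$ by any
finite extension. We may then assume that $X_K$ has a regular projective model $Y$ all of
whose fibers are trees of smooth, geometrically connected curves.

A cocycle $\sum(C_i,u_i)$ on such a tree has all $u_i$ constant. By localization,
$H^0(X_K,\sK_2)/H^0(Y,\sK_2)$ is therefore torsion. The group
$H^0(Y,\sK_2)\otimes\Q_p/\Z_p$ is divisible, and it is finite by \eqref{eqn:Suslin} and
\eqref{eqn:CTSS}. So it is zero, which proves our claim.

Passing to the limit in \eqref{eqn:Suslin}, we get
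\[
SK_1(X)\{p\}\cong\varinjlim_mH^0(X,W_m\Omega^2_{X,\log}).
\]
This group contains $H^0(W,W_m\Omega^2_{W,\log})=H^2_c(U,L_0/p^m)^\vee$ for every model
$W\to U$ and every $m$.

Given $m$, remove from $U$ a place $v$ whose decomposition group acts trivially on
$L_0/p^m$. As $U$ was already affine, \eqref{eqn:Comp} embeds
$H^0(K_v,L_0/p^m)\cong(\Z/p^m)^{\rk\,T}$ into $H^1_c(U,L_0/p^m)$. The kernel and
cokernel of an endomorphism of a finite free $\Z/p^m$-module are isomorphic. So
$H^2_c(U,L_0/p^m)$ has an element of order $p^m$. Hence $SK_1(X)\{p\}$ does not have
finite exponent. \qed

\subsection{Proof of Corollary~\ref{cor:Main-4}}
Case (1) is immediate from Theorem~\ref{thm:Main-2}. At a place of semistable reduction,
Raynaud's uniformization gives an exact sequence
\[
0\to\varprojlim_mB[p^m]\to T\to\Lambda_J\otimes\Z_p\to0
\]
of modules over the decomposition group. Here $B$ is an abelian variety with good
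reduction, $B[p^m]$ denotes its geometric torsion points, and $\Lambda_J$ is a lattice
with finite action whose rank is the toric rank.

In case (2) we have $B=0$, so the decomposition group acts on $T$ through a finite
quotient. The same holds if $T$ has rank one and $\Lambda_J\ne0$. In both situations
$T^{\deg}=T\otimes\Q_p$.

In case (3), the Verschiebung of the good model of $B$ is \'etale, so inertia acts on $T$
through a finite quotient. Since $\Lambda_J\ne0$, Frobenius has a root of unity as an
eigenvalue on $T$. Hence $T^{\deg}\ne0$. This subspace is $G_K$-stable, so it is all of
$T\otimes\Q_p$.

The assertion for $p$-rank one now follows from Theorems~\ref{thm:Main-2}
and~\ref{thm:Main-3}. Finally, an elliptic curve has potentially good reduction at every
place exactly when its $j$-invariant lies in $\ov\F_p$. \qed

\end{document}
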